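# A finitely presented group that does not coarsely embed into any uniformly convex Banach space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finitely presented group that admits no coarse embedding into any uniformly convex Banach space. The construction uses non-metric graphical small cancellation and does not need super-expanders of large girth. The same method gives, for every $p$, an infinite hyperbolic group with property (T) and a finite classical $C(p)$ presentation.

## 1. Introduction

Graphical small cancellation was introduced to build groups containing expanders, and hence admitting no coarse embedding into Hilbert space [Gro03, AD]. Gruber [Gru] showed that the non-metric condition $Gr(6)$ suffices to embed a sequence of finite graphs coarsely in a group. Osajda [Osa] constructed groups containing expanders isometrically.

It has remained open whether **every finitely generated group coarsely embeds into some uniformly convex Banach space**. The question goes back to Gromov [Gro95]; see also [Pes, §8, Question 1]. Kasparov and Yu [KY] proved that such an embedding implies the coarse geometric Novikov conjecture. The best previous results are the following.

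* Groups containing expanders do not coarsely embed into Banach lattices of finite cotype [Oza], uniformly curved spaces [Pis10], or spaces with Property (H) [BGL+]. It is unknown whether an arbitrary expander excludes all uniformly convex spaces.
* Lafforgue [Laf] and Mendel–Naor [MN] constructed *super-expanders*, which exclude all uniformly convex spaces. This settles the question for metric spaces of bounded geometry. The known ways of placing expanders in a group need large girth, and the existence of super-expanders of logarithmic girth is open [MN, §1.1], [Alt, §1.1].
* Arzhantseva, Druţu and Sapir [ADS] constructed groups with compression exponent zero in every uniformly convex space. These groups still embed coarsely into Hilbert space.
* Every finitely generated group coarsely embeds into some reflexive Banach space [BG].

We answer the question negatively.

**Theorem A.** *There is a finitely presented group $H$ with the following property. For every uniformly convex Banach space $E$ and every Lipschitz map $f:H\to E$, there is $K<\infty$ such that $f$ maps arbitrarily large finite subsets of $H$ to sets of diameter at most $K$. In particular, $H$ does not coarsely embed into any superreflexive Banach space.*

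Wise [Wis] cubulated finitely presented classical $C'(1/6)$ groups, so the infinite ones never have property (T). Graphical small cancellation groups can have property (T) [Gro03, OW], but I know of no earlier infinite example satisfying the classical $C(6)$ condition. Our second result shows that Wise's theorem fails under every non-metric condition $C(p)$.

**Theorem B.** *Let $p\ge7$ and let $E$ be a uniformly convex Banach space. There is an infinite torsion-free hyperbolic group with a finite classical $C(p)$ presentation that has property (T), and all of whose affine isometric actions on $E$ have a fixed point.*

We do not construct super-expanders of large girth, and we do not treat non-superreflexive spaces of nontrivial type.

**The method.** We use graphs in which a sparse set of the turns at each vertex forms an expander with respect to $E$. Paths using only these turns are so few that each one of length at most $T$ can be named by a word of bounded length, however large $T$ is. Declaring each path equal to its name gives a non-metric small cancellation presentation. Given these shortcuts, uniform convexity lets us perturb an $E$-valued map so as to reduce its energy by a fixed factor.

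For equivariant maps this proves Theorem B. For Theorem A we stack $k$ layers of shortcuts in a 2-complex with free fundamental group and take a random finite cover. After a few deletions, these covers embed in a single group for all $k$ at once.

The iteration is inspired by the zigzag constructions [RVW, MN] and by Dinur's alphabet reduction [Din]. Lemma 2.1 adapts the base graphs of [MN], which rest on Pisier's holomorphic semigroups [Pis82]. The martingale in Lemma 2.2 comes from [Bal, MN]. Lemma 4.2 extends the diagram argument of [Gru].

**Conventions.** Banach spaces are real. For a random vector $\xi$, write $\|\xi\|_2=(\mathbb E\|\xi\|^2)^{1/2}$. If $E$ is uniformly convex, then so is $L^2([0,1];E)$ [Day]. Hence all the $E$-valued $L^2$ spaces below share a modulus of convexity.

Graphs are directed and may have loops and multiple edges. An edge $e$ runs from $\iota e$ to $\tau e$. Paths and distances ignore directions unless stated otherwise. An edge labelling is *reduced* if distinct edges with the same initial vertex, or with the same terminal vertex, have distinct labels.

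## 2. A smoothing lemma

### 2.1. An expander with steps of low rank

Let $T$ and $q$ be powers of two with $q\ge128T$. Put
$$\mathbb F=\mathbb F_q,\qquad m=q/4,\qquad \ell=m/(32T).$$
Let $Z$ be the space of $m\times m$ Hankel matrices over $\mathbb F$, that is, matrices whose $(i,j)$ entry depends only on $i+j$. It has dimension $2m-1$ and contains the antidiagonal permutation matrix $J$.

For $t\in\mathbb F$, the matrix $H_t=(t^{i+j})_{0\le i,j<m}$ has rank one. By Vandermonde's determinant, any $2m-1$ of these matrices span $Z$.

A *step* is a matrix $s=\sum_{i=1}^{\ell}\lambda_iH_{t_i}$. It has rank at most $\ell$. In a *random step*, all the $\lambda_i$ and $t_i$ are independent and uniform in $\mathbb F$.

**Lemma 2.1.** *Fix $T$ and a uniformly convex space $E$. For all sufficiently large $q$ and all $a,b:Z\to E$,*
$$\|b(z)-\bar b\|_2\le16\,\|b(z+s)-a(z)\|_2,\qquad \|a(z)-\bar b\|_2\le17\,\|b(z+s)-a(z)\|_2 .$$
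*Here $z$ is uniform in $Z$, $s$ is an independent random step, and $\bar b$ is the mean of $b$.*

*Proof.* Let $V$ be the space of mean-zero functions $Z\to E$ with the $L^2$ norm. For $B\subset\mathbb F$, let $P_B:V\to V$ average over translations by the span of $\{H_t:t\in B\}$. These are contractive projections with $P_BP_{B'}=P_{B\cup B'}$, and $P_B=0$ when $|B|\ge q/2$. Put
$$\mathsf L=\sum_{t\in\mathbb F}(1-P_{\{t\}}),\qquad S_u=\exp(-u\mathsf L)=\mathbb E P_{B_u},$$
where $B_u$ contains each $t$ independently with probability $1-\exp(-u)$. By the law of large numbers, $\|S_u\|\to0$ as $q\to\infty$ for each $u\ge1$. We first extend this to every $u>0$.

Choose $\delta\in(0,1/2)$, depending only on $E$, so that vectors in the unit ball of $V$ with $\|\xi+\xi'\|>2-\delta$ satisfy $\|\xi-\xi'\|\le1/2$. Then every contractive projection $P$ satisfies $\|1-P\|\le2-\delta$. Indeed, suppose $\|\xi\|=1$ and $\|\xi-P\xi\|>2-\delta$. Then $\|\xi+P\xi\|\le1/2$. Applying $P$ gives $\|P\xi\|\le1/4$, so $\|\xi-P\xi\|\le5/4$, a contradiction.

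It follows that $\|1-S_u\|\le2-\delta$, and so $\|(1+S_u)^{-1}\|\le1/\delta$. Complexify $V$ with the norm $\|x+iy\|=\sup_\theta\|x\cos\theta+y\sin\theta\|$, which preserves the norms of real operators. For real $\theta\ne0$,
$$(\mathsf L+i\theta)\int_0^{\pi/|\theta|}\exp(-i\theta u)S_u\,du=1+S_{\pi/|\theta|}.$$
Hence $\|(\mathsf L+i\theta)^{-1}\|\le\pi/(\delta|\theta|)$. Contractivity of $S_u$ also gives $\|(\mathsf L+\lambda)^{-1}\|\le1/\operatorname{Re}\lambda$ for $\operatorname{Re}\lambda>0$.

A Neumann series now gives $\|(\mathsf L+\lambda)^{-1}\|\le K/|\lambda|$ on a sector $|\arg\lambda|\le\pi/2+2\varphi$. The standard contour integral [EN, §II.4.a] then gives $\|\exp(-\zeta\mathsf L)\|\le K'$ for $|\arg\zeta|<\varphi$. The constants $K,K'$ and $\varphi>0$ depend only on $\delta$.

For any unit vectors $\xi_q$ and unit functionals $\xi_q^*$, the holomorphic functions $\xi_q^*(\exp(-\zeta\mathsf L)\xi_q)$ are therefore uniformly bounded on a fixed sector. They tend to zero on $[1,\infty)$. By Vitali's theorem they tend to zero throughout the sector. Thus $\|S_u\|\to0$ for every $u>0$.

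Take $u=\ell/q=1/(128T)$, and take $q$ so large that $\|S_u\|\le1/2$. For $\xi=b-\bar b$ we obtain
$$\|\xi\|\le2\,\mathbb E\|\xi-P_{B_u}\xi\|.$$
The set $B_u$ is distributed as the set of values of $N$ uniform samples from $\mathbb F$, where $N$ is Poisson with mean $\ell$. Add samples to complete $\lceil N/\ell\rceil$ blocks of $\ell$ samples, obtaining a set $B'\supset B_u$. Then
$$\|\xi-P_{B_u}\xi\|=\|(1-P_{B_u})(\xi-P_{B'}\xi)\|\le2\|\xi-P_{B'}\xi\|.$$
The quantity $\|\xi-P_B\xi\|$ is subadditive in $B$, and $\mathbb E\lceil N/\ell\rceil\le2$. Hence $\|\xi\|\le8\,\mathbb E\|b-P_Bb\|$, where $B$ is a single random block.

For fixed $B$ and $s$ uniform in the corresponding span, $P_Bb(z)-a(z)$ is the conditional mean of $b(z+s)-a(z)$. Therefore $\|b-P_Bb\|\le2\|b(z+s)-a(z)\|_2$. Averaging over $B$ proves the first inequality. The second follows by the triangle inequality. ∎

### 2.2. Routes

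A *$Z$-graph* is a graph with edges indexed by elements of $Z$, such that each vertex $x$ has exactly one incoming edge $x_z^-$ and one outgoing edge $x_z^+$ of each index $z$. A step $s$ defines a permutation of the edges:
$$\sigma_s(x_z^-)=x^+_{z+J+s}.$$
A *random move* is the identity with probability $1/2$, and otherwise is $\sigma_s$ for a random step $s$.

Choose $T$ independent random moves and an independent cutoff. The cutoff equals $T$ with probability $1/2$ and is otherwise uniform in $\{0,\dots,T-1\}$. This experiment can be realized with $2T(2q^{2\ell})^T$ equally likely outcomes. That number is a power of two at most $|Z|$, so we may fix a map from $Z$ onto the outcomes with fibres of equal size.

For $z\in Z$, let $\sigma_{s_1},\dots,\sigma_{s_t}$ be the moves of the second kind made up to the cutoff in the corresponding outcome. Put $\pi_z=\sigma_{s_t}\cdots\sigma_{s_1}$. The *route* $(e,z)$ is the directed path with successive edges
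$$e,\quad\sigma_{s_1}e,\quad\sigma_{s_2}\sigma_{s_1}e,\quad\dots,\quad\pi_ze .$$

In the next lemma, a group $\Lambda$ acts freely on a $Z$-graph $X$, preserving indices, with finite quotient. It also acts on $E$ by affine isometries. Random edges and vertices are uniform among orbit representatives. For Theorem A, $\Lambda$ will be trivial.

Given an invariant set $U$ of edges, call a vertex $x$ *interior* if every edge with an endpoint within distance $T$ of $x$ lies in $U$. Let $I$ be the set of edges with both endpoints interior.

**Lemma 2.2.** *Let $E$ be uniformly convex and $0<\varepsilon\le1$. There is $T$ such that the following holds for all sufficiently large $q$. Let $X,\Lambda,U$ be as above, let $h$ be an equivariant $E$-valued function on the edges, and put*
$$D=\|1_U(e)\,(h(\pi_ze)-h(e))\|_2,$$
*with $e$ and $z$ independent and uniform. Then there is an equivariant function $g$ on the vertices such that:*

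1. $\|1_I(e)\,(g(\tau e)-g(\iota e))\|_2\le\varepsilon D$;
2. $\|1_I(e)\,(g(\iota e)-h(e))\|_2\le3D$;
3. *$g(x)$ is a convex combination of values of $h$ on edges in the ball of radius $T+1$ about $x$.*

*Proof.* Put $\beta=\varepsilon/100$. Let $e_0,e_1,\dots,e_T$ be the chain of random moves started at a uniform edge, and let $\mathsf P$ be its transition operator. The chain is stationary on $X/\Lambda$. Put $D_t=\|1_U(e_0)(h(e_t)-h(e_0))\|_2$. Then
$$D^2=\frac12D_T^2+\frac1{2T}\sum_{t<T}D_t^2 .$$
So $D_T\le2D$, and $D_t\le2D$ for at least $T/2$ values of $t<T$.

The sequence
$$N_u=1_U(e_0)\big((\mathsf P^{T-u}h)(e_u)-h(e_0)\big),\qquad0\le u\le T,$$
is a martingale whose norms increase to $D_T$. Hence there is $t<T$ with $D_t\le2D$ such that, for $u=T-t$,
$$\big\|\tfrac12(N_u+N_{u-1})\big\|_2\ge\|N_{u-1}\|_2\ge\|N_u\|_2-4D/T.$$
If $T$ is large enough in terms of $E$ and $\beta$, this implies $\|N_u-N_{u-1}\|_2\le\beta D$. Indeed, this is immediate if $\|N_u\|_2\le\beta D/2$. Otherwise divide by $\|N_u\|_2\le 2D$ and apply uniform convexity.

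Put $h'=\mathsf P^th$. By Jensen's inequality, $\|1_U(h'-h)\|_2\le2D$. Let $U'$ be the set of edges incident to an interior vertex. If $e_{u-1}\in U'$, then $e_0\in U$. By stationarity,
$$\|1_{U'}(e_0)\,(h'(e_1)-\mathsf Ph'(e_0))\|_2\le\beta D.$$
Each of the two kinds of move has probability $1/2$. Conditioning on each kind and subtracting gives
$$\|1_{U'}(e)\,(h'(\sigma_se)-h'(e))\|_2\le2\sqrt2\,\beta D\le3\beta D .$$

Define $g(x)=\mathbb E_zh'(x_z^+)$, which satisfies (3). At each interior vertex apply Lemma 2.1 to $a(z)=h'(x_z^-)$ and $b(z)=h'(x^+_{z+J})$. Averaging over the vertices gives
$$\|1_I(h'-g\circ\iota)\|_2\le48\beta D,\qquad\|1_I(h'-g\circ\tau)\|_2\le51\beta D.$$
These imply (1) and (2). ∎

## 3. Proof of Theorem B

Replace $E$ by $E\oplus_2\ell^2$. The fixed point property for this space implies it for each summand, and hence implies property (T) by the Delorme–Guichardet theorem.

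In this section put $r=9p+8$. Apply Lemma 2.2 with $\varepsilon=1/(2r)$, and write $N=|Z|$. Consider the $Z$-graph with one vertex and loops $x_y$, $y\in Z$. For $y,z\in Z$, let $w(y,z)$ be the word spelled by the route $(x_y,z)$, with its last letter omitted. It is a positive word of length at most $T$.

Choose positive words $b(y,z)$ of length $r$ such that:

* the five-letter subwords at different places of the words $b(y,z)$ are distinct, and none occurs in any $w(y',z')$;
* each letter occurs at most $2rN$ times in all the words $b(y,z)$ together.

Independent uniform words violate the first condition with probability at most $(r^2+rT)/N$, by a union bound. They violate the second with probability at most $1/r$, by Chebyshev's inequality. So the words exist for large $q$. Define
$$\Lambda=\langle\,x_y\ (y\in Z)\mid b(y,z)=w(y,z)\ \ (y,z\in Z)\,\rangle .$$

Cyclically reducing $bw^{-1}$ removes at most four letters from each end of $b$. It leaves a subword $b'$ of length at least $9p$. Suppose a nine-letter subword of $b'$ is read on a relator cycle. Being positive, it splits into at most two parts, each lying in one side of the relation. One part has at least five letters, so the occurrence is the original one.

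Thus no piece contains nine consecutive letters of $b'$. The relator cycles therefore satisfy $C(p)$, and no relator is a proper power. Such a group is hyperbolic, torsion-free and infinite [Gru, §§2 and 4].

Let $\Lambda$ act on $E$ by affine isometries. For $\xi\in E$ put $\delta(\xi)=\|x_y\xi-\xi\|_2$, with $y$ uniform. The Cayley graph of $\Lambda$ is a $Z$-graph. Apply Lemma 2.2 to $h(e)=(\iota e)\xi$, with $U$ the set of all edges. The relations, the bound on letter frequencies and Cauchy–Schwarz give $D\le\sqrt2\,r\,\delta(\xi)$. Hence $\xi'=g(1)$ satisfies
$$\delta(\xi')\le\delta(\xi)/\sqrt2,\qquad\|\xi'-\xi\|\le3\sqrt2\,r\,\delta(\xi).$$
Iterating gives a Cauchy sequence whose limit is a fixed point. ∎

## 4. A presentation with infinitely many layers

Sections 4–6 construct a group $G=G(T,q)$ for every pair $T,q$ as in §2.1. No Banach space is involved. From now on put
$$r=30,\qquad R=r+T+1,\qquad\Delta=6|Z|^2 .$$

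### 4.1. Letters and codes

Fix a set $\Theta$ of $(r+1)\Delta$ *tags*. For a large integer $M\ge m$, let $A$ be the space of $M\times m$ matrices over $\mathbb F$, and let $C=\mathbb F^M$ be the set of *colours*. We require
$$|C|\ge\Delta^{1000r}.\tag{1}$$
A *letter* is a symbol $[j,i,\theta,c,a]$. It has a *depth* $j\ge0$, a *position* $i\in\{0,\dots,r-1\}$, a tag $\theta\in\Theta$, a colour $c\in C$ and a *matrix* $a\in A$.

Suppose the edges of a $Z$-graph carry letters of one depth. The *anchor* of an edge $e$ is $\tau e$ if its position is $0$, and $\iota e$ otherwise. The *route path* of $(e,z)$ is the part of the route from the anchor of its first edge to the anchor of its last edge. Its label, the *route word*, is a positive word of length at most $T+1$, possibly empty.

We will impose the following rule on the matrices $a(e)$.

> **(V)** At every vertex $x$ there are $u,\psi\in A$ such that $a(x_z^-)=u+\psi z$ and $a(x_z^+)=u+\psi(z-J)$ for all $z\in Z$.

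Since $J$ is invertible, for each fixed $z$ the map $(u,\psi)\mapsto(a(x_z^-),a(x_z^+))$ is a bijection of $A^2$. On the other hand, (V) gives
$$a(\sigma_se)-a(e)\in As,$$
and $As$ is a space of dimension at most $M\ell$ consisting of matrices of rank at most $\ell$.

The *type* of a route consists of $z$ and the positions and tags of its edges. The number of types is independent of $M$. For a fixed type with steps $s_1,\dots,s_t$, consider all sequences of colours and matrices $(c_i,a_i)_{0\le i\le t}$ with $a_i-a_{i-1}\in As_i$. They form a vector space of dimension at most
$$M(m+T\ell+T+1)\le\tfrac32Mm .$$

A subspace of $A^2$ of dimension $\frac32Mm$ has $q^{Mm/2}$ cosets. For $M$ large, we can therefore embed these vector spaces affinely into distinct cosets, one for each type. Call the image of a route its *code*. The code determines the route word, apart from its depth.

For $\gamma\in A^2$ in the image of one of these embeddings, let $w_j(\gamma)$ be the corresponding route word in depth $j$. Taking $M$ large enough, use one further coset to arrange that every single letter of depth $j$ is also a value of $w_j$. Let $w_j$ be the empty word elsewhere. By construction,
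$$\text{the matrices of any two letters of }w_j(\gamma)\text{ differ by rank at most }T\ell=m/32.\tag{2}$$

### 4.2. Relations

Fix distinct $t_0,\dots,t_{r-1}\in\mathbb F$ and a matrix $a_*\in A$ of rank $m$. For $\alpha\in A^4$ put
$$p_\alpha(t)=a_*t^4+\alpha_3t^3+\alpha_2t^2+\alpha_1t+\alpha_0 .$$
Let $G_0$ be the group generated by all letters, subject to
$$\prod_{i=0}^{r-1}[\,j,i,\theta,c,p_\alpha(t_i)\,]=w_{j+1}(\alpha_2,\alpha_3)\qquad\text{for all }j,\theta,c,\alpha.\tag{3}$$
The relators are cyclically reduced and have length at most $R$. The finitely many letters of depth $0$ generate $G_0$. In these generators, **a letter of depth $j$ has length at most $r^j$.**

A *marker* is a five-letter subword of a left side of (3). Each relator contains six disjoint markers.

**Lemma 4.1.** *Each marker can be read in exactly one place on the disjoint union of the relator cycles.*

*Proof.* A marker determines $j,\theta,c$, its position, and, by interpolation, $\alpha$. Since it is a positive word with increasing positions, any other occurrence would lie in a right side of (3).

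The fourth divided difference of its five matrices equals $a_*$. It is also a linear combination of four differences of these matrices. By (2), an occurrence in a right side would give $\operatorname{rank}a_*\le m/8$, which is false. ∎

### 4.3. An embedding criterion

Let $\Gamma$ be a graph with a reduced labelling by letters. Call $\Gamma$ *saturated* if every path reading a marker extends to a closed path reading the corresponding relator cycle. A *piece* is a path in $\Gamma$ that has length at most $R$, or whose label can also be read starting at a different vertex of $\Gamma$. Let $G_\Gamma$ be the quotient of $G_0$ by the labels of all closed paths of $\Gamma$.

**Lemma 4.2.** *Let $\Gamma$ be saturated.*

1. *Every path in $\Gamma$ whose label is trivial in $G_0$ is closed.*
2. *Suppose that every closed path made of at most five pieces has label trivial in $G_0$. Then every path in $\Gamma$ whose label is trivial in $G_\Gamma$ is closed.*

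*Proof.* Suppose there is a non-closed path $P$ whose label is, in the free group, a product of $b$ conjugates of labels of closed paths and $s$ conjugates of relators (3) or their inverses. In case (1) we allow only $b=0$. Choose $P$ and the expression with $(b,s)$ lexicographically minimal. Since the labelling is reduced, we may assume that the labels of $P$ and of the closed paths are nonempty and cyclically reduced.

Van Kampen's construction [LS, §V.1] gives a diagram with $b$ *large* faces and $s$ *small* faces; by minimality none is discarded. It has no vertex of degree one. View it on the sphere. Each large face has a lift to a closed path in $\Gamma$. The boundary of the outer face, starting at a base vertex $o$, lifts to $P$.

An *arc* is a path whose interior vertices have degree two and differ from $o$. Minimality has three consequences.

* *An arc between a small face and a different face contains no marker.* If the other face is small, Lemma 4.1 would make the two faces cancel. If it is large or outer, saturation would let us absorb the small face into it. Either operation decreases $s$ and preserves $b$.
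* *An arc between two different faces, neither of them small, has distinct lifts to $\Gamma$ from its two sides.* Otherwise we could merge the faces and decrease $b$.
* *No large face has label trivial in $G_0$.* Otherwise we could replace it by small faces.

Merging a face with the outer face changes $P$ but preserves its endpoints, so these operations are all allowed.

If the 1-skeleton has no bridge, let $K$ be the whole 1-skeleton and put $o'=o$. Otherwise the tree of its 2-edge-connected components has at least two leaves. Let $K$ be a leaf component not containing $o$, and let $o'$ be the vertex at which its bridge is attached.

In both cases $K$ is connected and bridgeless and has an edge. All its faces but one are small or large faces of the diagram. Its vertices other than $o'$ have the same degree as in the diagram.

Cut $K$ into arcs at $o'$ and at the vertices of degree at least three. Each arc separates two different faces. A small face of $K$ has at least six arcs, because each of its six disjoint markers must be cut. A large face of $K$ has at least six arcs, because these arcs are pieces and its label is nontrivial in $G_0$.

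Let $n_0,n_1,n_2$ be the numbers of cutting vertices, arcs and faces. Then $2n_1\ge3n_0-1$ and $2n_1\ge6(n_2-1)+1$. Hence
$$2=n_0-n_1+n_2\le\frac{2n_1+1}3-n_1+\frac{2n_1+5}6=\frac76,$$
a contradiction. ∎

## 5. Finite labelled complexes

### 5.1. The complex $B_k$

Fix $k\ge1$. We define finite $Z$-graphs $X_k,X_{k-1},\dots,X_0$. The edges of $X_j$ have depth $j$ and are partitioned into directed paths called *strands*.

The graph $X_k$ has one vertex and $|Z|$ loops. Each loop is a strand and has position $0$.

Given $X_{j+1}$, the vertices of $X_j$ are the pairs $(e,i)$, where $e$ is an edge of $X_{j+1}$ and $0\le i<r$. For each $e$ and each $z\in Z$, add the strand
$$(e,0)\to(e,1)\to\dots\to(e,r-1)\to(\pi_ze,0).$$
Its edges have index $z$ and positions $0,\dots,r-1$. Since $\pi_z$ is a permutation, $X_j$ is a $Z$-graph. Write $\hat e=(e,0)$, and call the other vertices *inner*.

Form $B_k$ from these graphs by identifying each $\hat e$ with the anchor of $e$. Then, for each $(e,z)$, attach a 2-cell between its strand and its route path.

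An anchor is an inner vertex or the vertex of $X_k$, and it anchors at most $2|Z|$ edges. So all degrees in $B_k$ are at most $2|Z|+4|Z|^2\le\Delta$. Greedily assign tags to the strands so that distinct strands sharing a vertex of $B_k$ have distinct tags.

The 2-cells can be collapsed through edges of their strands, in order of increasing depth. Hence $F=\pi_1B_k$ is free of finite rank. The same collapses show that the subcomplex $B^{\ge j}$, consisting of the strands of depth at least $j$ and their 2-cells, is $\pi_1$-injective.

Every cover $Y$ of $B_k$ inherits strands, positions, tags and $Z$-graphs $X_j(Y)$. For each edge $e$ of $X_{j+1}(Y)$, there is a vertex $\hat e$ of $X_j(Y)$ located at the anchor of $e$. Lifting the 2-cells shows that the strand $(e,z)$ runs from $\hat e$ to $\widehat{\pi_ze}$.

An *admissible labelling* of $Y$ gives each strand a colour and each edge a matrix so that:

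* (V) holds in every $X_j(Y)$;
* the matrices on each strand $(e,z)$ are $p_\alpha(t_0),\dots,p_\alpha(t_{r-1})$ for some $\alpha$ such that $(\alpha_2,\alpha_3)$ is the code of the route $(e,z)$.

Every edge then carries a letter, and every 2-cell reads a relation (3). The choice of tags makes the labelling reduced. It also forces every path reading a marker to lie in a single strand.

**Lemma 5.1.** *Every colouring of the strands of the universal cover $\widetilde B_k$ extends to an admissible labelling.*

*Proof.* Give every edge of depth $k$ the matrix $0$. Suppose all depths greater than $j$ have been labelled. Consider a component of the preimage of $B^{\ge j}$. It is simply connected.

Inside it, collapse each component $K$ of the preimage of $B^{\ge j+1}$ to a point. The result is still simply connected. It consists of $r$-gons meeting only at corners, one for each strand of depth $j$. So the following bipartite graph is a tree: join each such strand to its $r-1$ inner vertices and to the component $K$ containing its endpoints.

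Root this tree at a component $K$ and label outwards.

* On reaching a component $K$, at most one of its strands has been labelled. Choose the parameters $(u,\psi)$ at all vertices $\hat e$ in $K$ compatibly with the first and last matrices of that strand. This is possible by the bijection noted after (V), even if the two ends are the same vertex.
* On reaching an inner vertex, exactly one strand through it has been labelled. Its two matrices there determine $(u,\psi)$.
* On reaching a strand, exactly two of its matrices have been prescribed. Its route determines $\alpha_2,\alpha_3$. Choose $\alpha_0,\alpha_1$ to interpolate the two prescribed values.

This labels depth $j$, and the lemma follows by downward induction. ∎

### 5.2. Random finite covers

The admissible labellings of $\widetilde B_k$ form a compact affine space $\Omega$ over $\mathbb F$. It is defined by finitely many $F$-orbits of affine equations, each involving finitely many edges. Give $\Omega$ its uniform (Haar) probability measure, which is $F$-invariant. By Lemma 5.1, **the colours of the strands are independent and uniform.**

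Fix a basis of $F$ and its Cayley tree. Fix a finite set $\mathcal D$ of representatives for the $F$-orbits of vertices and edges. Choose a ball $O$ about $1$ in $F$ such that $O\mathcal D$ contains the support of one equation from each orbit. Define the *state* at $g\in F$ to be the labelling of $gO\mathcal D$, translated back to $O\mathcal D$.

In terms of states, $\Omega$ is defined by affine conditions on single states and by agreement of adjacent states on their overlap. Adjacent agreement suffices because the elements $g$ for which $gO\mathcal D$ contains a given edge form a subtree.

After the state at $g$ is fixed, the solution space is a product over the branches at $g$. These branches are thus conditionally independent, and the states form a Markov chain indexed by the Cayley tree. Let $\mu(a)$ be the probability of a state $a$. For a basis element $v$, let $\mu_v(a,b)$ be the probability of states $a,b$ at $1,v$. These numbers are rational. Discard states of probability zero.

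Let $n$ tend to infinity through multiples of the denominators. Assign states to the points of $[n]=\{1,\dots,n\}$ so that exactly $n\mu(a)$ points have state $a$. For each basis element $v$, independently choose a uniform permutation of $[n]$ among those taking exactly $n\mu_v(a,b)$ points of state $a$ to points of state $b$, for all $a,b$.

This gives a right action of $F$ on $[n]$ and a finite, possibly disconnected, cover
$$Y=[n]\times_F\widetilde B_k,\qquad[xg,d]=[x,gd].$$
Label the edge $[x,d]$, for $d\in\mathcal D$, according to the state of $x$. All adjacent pairs of states satisfy the defining conditions, so this labelling is admissible. In this section, implicit constants may depend on everything fixed before $n$.

**Lemma 5.2.** *Let $Q_1,Q_2$ be subtrees of $F$ containing $1$, each of size at most $n^{1/3}$, with prescribed patterns of states. Let $x_1,x_2\in[n]$ be independent and uniform. Consider the event that all points $x_ig$, for $g\in Q_i$ and $i=1,2$, are distinct and have the prescribed states. Its probability is $1+o(1)$ times the product of the probabilities of the two patterns in $\Omega$, uniformly in the trees and patterns. The analogous statement holds for one tree.*

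*Proof.* Patterns of probability zero never occur. For the others, expose the permutations outwards along the trees. Suppose $N\le2n^{1/3}$ values have been exposed, $x$ has state $a$, and $xv$ is not yet exposed.

By symmetry among the unexposed points, $xv$ has state $b$ with probability
$$\frac{n\mu_v(a,b)-O(N)}{n\mu(a)-O(N)}.$$
Given this, it is a new point with probability $1-O(N/n)$. The same applies to $v^{-1}$. Each step therefore contributes the corresponding Markov transition probability times $1+O(n^{-2/3})$. The two roots contribute the same relative error, and there are $O(n^{1/3})$ steps. ∎

Put $\rho=\frac12(16r^3|Z|)^{-2}\Delta^{-6R}$. A path is *simple* if it repeats no vertex.

**Proposition 5.3.** *There are admissibly labelled finite covers $Y_k\to B_k$, integers $R\le L_1<L_2<\cdots$, and sets of "$i$-bad" vertices of $Y_k$ for $1\le i\le k$, such that:*

1. *the proportion of $i$-bad vertices in $Y_k$ is at most $\rho^i$;*
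2. *a closed path in $Y_k$ staying within distance $9L_k$ of a vertex that is not $k$-bad has label trivial in $G_0$;*
3. *simple paths of length $L_k$ in $Y_k$ that start at distinct vertices, neither $k$-bad, have different labels;*
4. *for $i<k$, if a simple path of length $L_i$ in $Y_k$ has a label that can be read in $Y_i$, then its initial vertex is $i$-bad.*

*Proof.* We argue by induction on $k$, arranging in addition that
$$|V(Y_k)|\le\Delta^{300L_k},\qquad2^{k+1}\Delta^{-L_k}\le\rho^k.\tag{4}$$
Take the random cover $Y$ above and put $L=\lfloor\frac1{100}\log_\Delta n\rfloor$. For large $n$ we have $n\le\Delta^{200L}$, and $L_k=L$ satisfies (4) and exceeds $R$ and all earlier $L_i$.

Choose a subtree $Q\ni1$ such that $Q\mathcal D$ contains the $10L$-neighbourhood of $\mathcal D$. Its elements can be taken of length $O(L)$, with
$$|Q|=O(L\Delta^{10L})=O(n^{1/10}\log n).$$
The subtree $Q^+$ spanned by $QQ^{-1}Q$ has size at most $n^{1/3}$ for large $n$.

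Call a vertex $[x,d]$, with $d\in\mathcal D$, *regular* if $g\mapsto xg$ is injective on $Q^+$. By Lemma 5.2, the expected proportion of regular vertices tends to $1$. At a regular vertex, the map $\widetilde B_k\to Y$ is injective on the ball of radius $10L$ about a lift. A closed path staying within distance $9L$ of that vertex therefore lifts to a closed path in $\widetilde B_k$. Its label is trivial in $G_0$.

We count pairs of equally labelled simple paths of length $L$ starting at distinct regular vertices $[x,d]$ and $[x',d']$. Their lifts are simple, so each lift meets at least $L/r$ strands.

If $xQ\cap x'Q=\varnothing$, Lemma 5.2 and (1) bound the expected number of such pairs by
$$O\big(n^2\Delta^{2L}|C|^{-L/r}\big)=o(1).$$

Otherwise $x'=xg$ for some $g\in QQ^{-1}$. Lift the paths to $\widetilde B_k$, starting at the distinct vertices $d$ and $gd'$. Both lifts lie in $Q^+\mathcal D$. Their depths, positions, tags and directions must agree. These data already form a reduced labelling, so corresponding edges are distinct. Having equal positions, corresponding edges lie in different strands.

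Thus each of at least $L/r$ strands must have the same colour as some specified other strand. These equations have rank at least $L/(2r)$. By Lemma 5.2 for $Q^+$, the expected number of pairs in this case is
$$O\big(n|Q|^2\Delta^{2L}|C|^{-L/(2r)}\big)=o(1).$$

Declare the non-regular vertices $k$-bad. With probability tending to $1$, statements (2) and (3) hold, and so does (1) for $i=k$.

For $i<k$, declare $i$-bad exactly the initial vertices described in statement (4). By Lemma 5.2 and the inductive bounds, their expected proportion is at most
$$o(1)+(1+o(1))\,|V(Y_i)|\,\Delta^{2L_i}|C|^{-L_i/r}\le\Delta^{-L_i}$$
for large $n$. By Markov's inequality, their proportion exceeds $\rho^i$ with probability at most $2^{-i-1}$. These probabilities sum to at most $1/2$, so a suitable cover exists. ∎

## 6. The group $G(T,q)$

We obtain a graph $\Gamma_k$ from the 1-skeleton of $Y_k$ by deleting edges and keeping all vertices.

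First, for each $i\le k$, delete all edges of depth at most $i$ at each $i$-bad vertex. Then, whenever the boundary of a 2-cell contains a deleted edge, delete the whole strand of that cell. Repeat until nothing changes.

Deletion spreads only within a strand and towards smaller depths. Hence:

> **(D)** Every deleted edge has depth at most $i$ and lies within distance $(i+2)R$ of an $i$-bad vertex, for some $i$.

Put $\Gamma=\bigsqcup_k\Gamma_k$ and $G=G(T,q)=G_\Gamma$.

**Proposition 6.1.** *There is a map $\phi:V(\Gamma)\to G$, injective on each component, such that $\phi(\iota e)^{-1}\phi(\tau e)$ is the letter on $e$ for every edge $e$ of $\Gamma$.*

*Proof.* A map respecting the letters exists by the definition of $G$. For injectivity we verify the hypotheses of Lemma 4.2.

A path in $\Gamma$ reading a marker lies in a strand that was not deleted. The whole boundary of its 2-cell therefore survives. So $\Gamma$ is saturated.

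Next let $i\le k$. There are no equally labelled simple paths of length $L_i$ with distinct initial vertices, one in $\Gamma_i$ and the other in $\Gamma_k$. For $i=k$ this follows from Proposition 5.3(3), since $k$-bad vertices are isolated. For $i<k$, the second path would start at an $i$-bad vertex along an edge of depth at most $i$. Such edges were deleted.

We claim that every piece in $\Gamma_k$ stays within distance $L_k$ of its initial vertex, where distances are measured in $Y_k$. This is clear for pieces of length at most $R$.

Otherwise, let $P$ in $\Gamma_k$ and $P'$ in $\Gamma_l$ have equal labels and distinct initial vertices. Put $L=L_{\min(k,l)}$. Suppose one of them reaches distance $L$ from its initial vertex, and stop both when this first happens. By Proposition 5.3(2) and Lemma 4.2(1), a subpath of either stopped path is closed exactly when its label is trivial in $G_0$.

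We can therefore erase closed subpaths from both simultaneously. This leaves equally labelled simple paths of length at least $L$, which we have just excluded. The claim follows.

A nonempty closed path in $\Gamma_k$ made of at most five pieces thus stays within distance $5L_k$ of its initial vertex. That vertex is not isolated, so it is not $k$-bad. By Proposition 5.3(2), the label is trivial in $G_0$. Now Lemma 4.2(2) applies. ∎

## 7. Proof of Theorem A

**Proposition 7.1.** *Let $E$ be uniformly convex, and choose $T,q$ by Lemma 2.2 with $\varepsilon=1/(2r)$. Give $G=G(T,q)$ the word metric of the letters of depth $0$. For every 1-Lipschitz map $f:G\to E$ and every $k\ge1$, some ball of radius $64rT$ in $E$ contains the images of at least $(r|Z|)^k/(2\Delta)$ elements of $G$.*

*Proof.* Fix $k$. Write $X_j$ for $X_j(Y_k)$ and $\mathcal E_j$ for its edge set, including the deleted edges. Put $f_0=f\circ\phi$, and regard it also as a function on the vertices of each $X_j$. It changes by at most $r^j$ across a surviving edge of depth $j$.

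**Step 1: deletions are rare at large depth.** For $1\le j\le k$, call $e\in\mathcal E_j$ *safe* if no deleted edge of depth at least $j-1$ meets the ball of radius $2R$ about $\iota e$ in $Y_k$. Let $\eta_j$ be the proportion of unsafe edges in $\mathcal E_j$.

By (D), an unsafe edge starts within distance $(i+4)R$ of an $i$-bad vertex, for some $i\ge\max(1,j-1)$. Each such vertex accounts for at most $\Delta^{6Ri}$ edges. Also
$$|V(Y_k)|\le|\mathcal E_0|=(r|Z|)^j|\mathcal E_j|.$$
Since $j\le2i$ for all the relevant $i$, the choice of $\rho$ gives
$$(4r)^{2j}\eta_j\le\sum_{i\ge1}(16r^3|Z|)^{2i}\Delta^{6Ri}\rho^i=1.\tag{5}$$

**Step 2: smoothing through the layers.** We construct functions $g_j:V(X_j)\to E$ satisfying
$$\sup_x\|g_j(x)-f_0(x)\|\le4Tr^j.\tag{6}$$
Start with $g_0=f_0$. Define the energy
$$\delta_j=\big\|1_{\{e\text{ survives}\}}\,(g_j(\tau e)-g_j(\iota e))\big\|_2,\qquad e\text{ uniform in }\mathcal E_j .$$
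Then $\delta_0\le1$.

Given $g_{j-1}$, put $h(e)=g_{j-1}(\hat e)$ for $e\in\mathcal E_j$. Let $U$ be the set of edges $e$ for which all the strands $(e,z)$ survive. The strand $(e,z)$ has length $r$ and joins $\hat e$ to $\widehat{\pi_ze}$. The strands partition $\mathcal E_{j-1}$. By Cauchy–Schwarz,
$$\|1_U(e)\,(h(\pi_ze)-h(e))\|_2\le r\delta_{j-1}.$$
Both endpoints of a safe edge are interior for $U$. So Lemma 2.2 gives $g_j$ with
$$\|1_{\rm safe}(e)\,(g_j(\tau e)-g_j(\iota e))\|_2\le\tfrac12\delta_{j-1},\tag{7}$$
$$\|1_{\rm safe}(e)\,(g_j(\iota e)-g_{j-1}(\hat e))\|_2\le3r\delta_{j-1}.\tag{8}$$

At vertices that are not endpoints of safe edges, redefine $g_j$ to equal $f_0$. This does not affect (7) or (8).

At an endpoint $x$ of a safe edge, $g_j(x)$ is a convex combination of values $g_{j-1}(\hat e)$. The anchor of each such $e$ is joined to $x$ by at most $T+1$ surviving edges of depth $j$. Hence
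$$\|g_j(x)-f_0(x)\|\le4Tr^{j-1}+(T+1)r^j\le4Tr^j,$$
which proves (6).

By (6), $g_j$ changes by at most $9Tr^j$ across any surviving edge. Combining this with (5) and (7),
$$\delta_j\le\tfrac12\delta_{j-1}+9Tr^j\sqrt{\eta_j}\le\tfrac12\delta_{j-1}+9T\,4^{-j}.$$
Therefore
$$\sum_{j=0}^k\delta_j\le2(1+3T)\le8T.\tag{9}$$

**Step 3: concentration on descendants.** Call $e$ the *parent* of every edge in every strand $(e,z)$. The parent map $\mathcal E_{j-1}\to\mathcal E_j$ has fibres of size $r|Z|$.

Let $e_0$ be uniform in $\mathcal E_0$, and let $e_j$ be the parent of $e_{j-1}$. Then $e_j$ is uniform in $\mathcal E_j$. Let $\mathcal S$ be the event that $e_1,\dots,e_k$ are all safe. By (5), it has probability at least $3/4$.

Following the strand from $\hat e_j$ to $\iota e_{j-1}$ and using (8) gives
$$\|1_{\mathcal S}\,(g_{j-1}(\iota e_{j-1})-g_j(\iota e_j))\|_2\le r\delta_{j-1}+3r\delta_{j-1}.$$
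Summing over $j$ and applying (9),
$$\|1_{\mathcal S}\,(f_0(\iota e_0)-g_k(\iota e_k))\|_2\le32rT .$$
By Chebyshev's inequality, with probability at least $1/2$ the event $\mathcal S$ holds and this distance is at most $64rT$.

So for some fixed $e_k$, both conditions hold for at least half of its $(r|Z|)^k$ descendants $e_0$. On $\mathcal S$, the edge $e_0$ is joined to $e_k$ by surviving strands. The initial vertices of these descendants thus lie in one component of $\Gamma_k$, and there are at least $(r|Z|)^k/(2\Delta)$ of them. By Proposition 6.1, $\phi$ maps them to distinct elements of $G$. ∎

**Completion of the proof.** The groups $G(T,q)$ are recursively presented, uniformly in $T$ and $q$. Indeed, the alphabets, codes and complexes $B_k$ are effectively constructible. Each $Y_k$ can be found by searching through finite $F$-sets and labellings until the requirements in the proof of Proposition 5.3 hold. Each requirement is a finite check, since statement (2) there follows from regularity.

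The direct sum of all the groups $G(T,q)$ is therefore countable and recursively presented. By the Higman–Neumann–Neumann and Higman embedding theorems [LS, §§IV.3 and IV.7], it embeds in a finitely presented group $H$.

Let $E$ be uniformly convex and $f:H\to E$ Lipschitz. Choose $T,q$ as in Proposition 7.1. The restriction of $f$ to the finitely generated subgroup $G(T,q)$ is Lipschitz for the word metric of that subgroup. After rescaling, Proposition 7.1 gives arbitrarily large finite subsets of $H$ whose images have uniformly bounded diameter.

Balls in $H$ are finite, so the diameters of these subsets tend to infinity. Hence $f$ is not a coarse embedding. Finally, every coarse embedding of a finitely generated group is Lipschitz, and every superreflexive space has an equivalent uniformly convex norm [Enf]. This proves Theorem A. ∎
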